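\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\numberwithin{equation}{section}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\FF{\mathbb{F}}
\def\Hc{\mathcal{H}}
\def\Lc{\mathcal{L}}
\def\del{\partial}
\def\ol{\overline}
\def\wt{\widetilde}
\def\lra{\longrightarrow}
\def\tr{\operatorname{tr}}
\def\Ker{\operatorname{Ker}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\pf{\noindent{\sl Proof:} }

\title{Milnor fibers over real and complex line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Hc$ be an arrangement of $n$ projective lines, not all through one point, and let $F$ be its Milnor fiber. For real $\Hc$ we prove that the eigenvalues $\neq 1$ of the monodromy on $H^1(F)$ are simple and have order $3$ or $4$. Further, a rank $1$ local system with nontrivial monodromy around every line has $\dim H^1\leq 1$. The proof uses ``sector diagrams'', which represent a cohomology class by numbers attached to real angles, subject to one set of equations in the real direction and another in the imaginary direction. For complex $\Hc$ we prove that all the eigenvalues have order $\leq 5$ and that $b_1(F)\leq n+35$. As a consequence, the monodromy is trivial if the graph of double points is connected, as conjectured by Salvetti and Serventi.
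\end{abstract}

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

\paragraph*{}
Let $\Hc$ be an arrangement of $n$ lines in $\PP^2=\PP^2(\CC)$, not all passing through one point. Let $U$ be its complement and $f$ the product of the linear equations of the lines. The {\em Milnor fiber} $F=\{f=1\}\subset\CC^3$ carries the monodromy transformation, which is multiplication by $e^{2\pi i/n}$. Its characteristic polynomial on $H^1(F,\CC)$ has the form
\[
\Delta(t)\,=\,(t-1)^{n-1}\prod_{k|n,\ k\geq 2}\Phi_k(t)^{e_k},
\]
where $\Phi_k$ is the $k$th cyclotomic polynomial. We put $e_k=0$ for $k\nmid n$. It is a long-standing problem to determine which $k$ can occur and how large $e_k$ can be. In the known examples $k\leq 4$ and $e_k\leq 2$. Papadima and Suciu \cite{PS2} conjectured that $e_k=0$ for all prime powers $k\geq 5$; the other values of $k$ were also left open there. For real arrangements, Yoshinaga \cite{Y1} found only $k=3$ and $e_3=1$ in his examples, and asked whether this is a general phenomenon.

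\vskip .2cm

In this paper we prove the following, see Theorems \ref{thm:real} and \ref{thm:complex}.
\begin{itemize}
\item[(1)] If $\Hc$ is real, then
\[
\Delta(t)\,=\,(t-1)^{n-1}(t^2+t+1)^{e_3}(t^2+1)^{e_4},\qquad e_3,e_4\in\{0,1\}.
\]
If $\Hc$ is moreover simplicial, then $e_4=0$.

\item[(2)] If $\Hc$ is real, then $\dim H^1(U,\Lc)\leq 1$ for every rank $1$ local system $\Lc$ with nontrivial monodromy around each line.

\item[(3)] For any complex $\Hc$ we have $e_k=0$ for $k\geq 6$, and $b_1(F)\leq n+35$.
\end{itemize}
Thus the vanishing predicted by Papadima and Suciu holds for all real arrangements. For complex ones it holds with the possible exception of $k=5$, and there are only finitely many possibilities for $\Delta(t)/(t-1)^{n-1}$. We also deduce, in Corollary \ref{cor:graph}, the conjecture of Salvetti and Serventi \cite{SS} on the graph of double points, previously proved under extra hypotheses in \cite{Ba,SS}.

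Two cases remain undecided. We do not know whether $k=4$ occurs for a real non-simplicial arrangement, or whether $k=5$ occurs for a complex one.

\paragraph*{}
Earlier results fall into three groups. The vanishing criteria of Libgober \cite{Li}, Cohen--Dimca--Orlik \cite{CDO} and Bailet--Dimca--Yoshinaga \cite{BDY} apply when the points of multiplicity divisible by $k$ miss some line or satisfy another condition of position. The modular inequalities of \cite{PS1} bound $e_k$ for prime powers $k$, and they lead to a formula for $\Delta(t)$ when all multiplicities are $\leq 3$, see \cite{PS2}. Finally, for real arrangements, $H^1$ has been computed from the real picture by Yoshinaga \cite{Y1}, Bailet--Settepanella \cite{BS} and Xie--Yu \cite{XY}. In particular, the bound $e_k\leq 1$ is proved in \cite{Y1} when $\Hc$ contains a ``sharp pair'' of lines, i.e., a pair bounding a region with no intersection points inside. As far as we know, no bound on $k$ or on $e_k$ independent of $\Hc$ was available, even in the real case.

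\paragraph*{}
Our diagrams in the real case resemble the {\em matrix diagrams} of Kapranov and Schechtman \cite{KS2}, see also \cite{KS1}. They filter $\CC^r$ by the tube cells $\RR^r+iA$ and obtain linear algebra data with two families of maps: $\del'$, which moves the real part, and $\del''$, which moves the imaginary part. We use the tube decomposition rather than the resulting equivalence of categories. Applied to cohomology with compact support on a blow-up of $\PP^2$, it identifies $H^1(U,\Lc)$ with $\Ker\del'\cap\Ker\del''$ in a small diagram made of real angles (\S\ref{sec:tube}). A closely related system of equations on angles is obtained in \cite{XY} by Borel--Moore homology.

The two families of maps play different parts. The equation $\del'=0$, together with Kelly's proof of the Sylvester--Gallai theorem \cite{Cox}, gives a point at which all but three angles carry the value $0$. The equation $\del''=0$ leaves at most one degree of freedom at that point. Arguments of Sylvester--Gallai type were used for real nets in \cite{TY}.

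The other ingredient, valid for complex arrangements as well, is the isotropic vector $i\,x\cup\ol x$ associated to a class $x$ (\S\ref{sec:iso}). It generalizes the class of a fiber of a pencil, as studied in \cite{LY,PY}. We average it over $x$, as in the proof of Welch's inequality \cite{W}, and compare the result with Langer's inequality \cite{La}. This gives (3). For real $\Hc$, complex conjugation forces all these vectors to be proportional, and this completes the proof of (1) and (2) in \S\ref{sec:conj}.

\section{Generalities on line arrangements}

Throughout, $\Hc$ is as in the Introduction, and $f_H$ is a linear equation of $H\in\Hc$. A {\em vertex} is a point $p$ lying on $m_p\geq 2$ lines of $\Hc$. It is called a {\em multiple point} if $m_p\geq 3$. Counting pairs of lines gives
\be\label{eq:pairs}
\sum_p m_p(m_p-1)\,=\,n(n-1).
\ee
We will use the following result of Langer (\cite{La}, Prop. 11.3.1).

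\begin{thm}\label{thm:langer}
If $m_p\leq 2n/3$ for all vertices $p$, then $\sum_p m_p\geq n^2/3+n$. Therefore, by \eqref{eq:pairs},
\[
\sum_p m_p(m_p-2)\,<\,\tfrac23\,n^2. \tag*{\qed}
\]
\end{thm}

Let $X$ be the blow-up of $\PP^2$ at all multiple points. We denote by $E_p$ the exceptional curves, by $\wt H$ the strict transform of $H$, and by $\ell$ the class of a generic line. The classes $\ell, E_p$ form an orthogonal basis of $H^2(X,\RR)$, with $\ell^2=1$ and $E_p^2=-1$. In particular, a subspace of $H^2(X,\RR)$ consisting of isotropic vectors has dimension $\leq 1$.

\vskip .2cm

We say that $\Hc$ is {\em real} if the $f_H$ have real coefficients. In this case the components of $U(\RR)$, called {\em chambers}, are convex polygons. The arrangement is {\em simplicial} if they are all triangles.

For a multiple point $p$ of a real arrangement, the points $E_p\cap\wt H$ divide the circle $E_p(\RR)$ into $m_p$ open {\em arcs}. An arc corresponds to a pair of opposite sectors at $p$, and so lies in the boundary of two chambers. It also lies in the boundary of the two {\em hemispheres} at $p$, i.e., of the components of $E_p\setminus E_p(\RR)$.

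\section{Generalities on local systems and cyclic covers}\label{sec:loc}

The material of this section is standard, cf. \cite{Es,CS}. Choose rational numbers $\alpha_H\in(0,1)$, $H\in\Hc$, with integer sum. Fix $H_0\in\Hc$ and put $f^\alpha=\prod_H (f_H/f_{H_0})^{\alpha_H}$. Let $\Lc$ be the local system on $U$ formed by constant multiples of the branches of $f^\alpha$. Its monodromy around $H$ is $e^{2\pi i\alpha_H}$. Every rank $1$ local system of finite order with nontrivial monodromy around each line is obtained in this way. We write $V=H^1(U,\Lc)$.

A multiple point $p$ is {\em resonant} if $\sum_{H\ni p}\alpha_H$ is an integer. Put
\[
E_p^\circ\,=\,E_p\setminus\bigcup_H\wt H,\qquad X^\circ\,=\,U\ \cup\bigcup_{p\text{ resonant}}E_p^\circ .
\]
Then $\Lc$ extends to $X^\circ$.

\begin{prop}\label{prop:clean}
We have $H^1_c(X^\circ,\Lc)=H^1(X^\circ,\Lc)=V$. For a resonant $p$, we have $H^1_c(E_p^\circ,\Lc)=H^1(E_p^\circ,\Lc)$.
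\end{prop}

\pf The complement of $j:X^\circ\hookrightarrow X$ is a divisor with normal crossings, and $\Lc$ has nontrivial monodromy around each of its components. Therefore $j_!\Lc=Rj_*\Lc$, which gives the first equality. The same argument applies to $E_p^\circ$. The second equality follows from the Gysin sequence, since $H^0(E_p^\circ,\Lc)=0$. \qed

\vskip .2cm

We denote by $x|_p\in H^1(E_p^\circ,\Lc)$ the restriction of $x\in V$, and define the {\em support} of $x$ as
\[
P(x)\,=\,\{p\text{ resonant}\ |\ x|_p\neq 0\}.
\]

Let $k$ be the order of $\Lc$ and $Y^\circ\to X^\circ$ the cyclic cover of degree $k$ trivializing $\Lc$. Extend it to a morphism $\pi:Y\to X$, where $Y$ is a smooth projective surface with an action of the deck group. The map $H^1(Y)\to H^1(Y^\circ)$ is injective, and its image contains the image of $H^1_c(Y^\circ)$. So Proposition \ref{prop:clean} identifies $V$ with an eigenspace of the deck group in $H^1(Y,\CC)$. We get the Hodge decomposition
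\[
V\,=\,V^{1,0}\oplus V^{0,1}.
\]
Here $V^{1,0}$ consists of the holomorphic $1$-forms on $Y$ of the shape $f^{-\alpha}\omega$, with $\omega$ a rational form on $\PP^2$. The space $V^{0,1}$ is the complex conjugate of the space $V^{1,0}$ for the exponents $1-\alpha_H$. In the same way $H^1(E_p^\circ,\Lc)$ has a Hodge decomposition, and $x\mapsto x|_p$ preserves types.

\vskip .2cm

The Milnor fiber corresponds to equal exponents $\alpha_H=\alpha$, where $\alpha$ has denominator exactly $k$ and $k|n$. In this case we write $W_\alpha$ for $V^{1,0}$. The space $V$ is an eigenspace of the monodromy in $H^1(F)$, for a primitive $k$th root of unity \cite{CS}. So
\be\label{eq:ek}
e_k\,=\,\dim W_\alpha+\dim W_{1-\alpha}\qquad\text{for each }\alpha\in(0,1)\text{ with denominator }k.
\ee
A multiple point $p$ is now resonant iff $k|m_p$. Let $z$ be an affine coordinate on $E_p$ in which the punctures $z_1,\dots,z_{m_p}$ are finite. The restriction of $\eta\in W_\alpha$ is holomorphic on the cyclic cover of $E_p$, which means that
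\be\label{eq:SC}
\eta|_p\,=\,g(z)\prod_{j=1}^{m_p}(z-z_j)^{-\alpha}\,dz,\qquad g\in\CC[z],\quad \deg g\leq m_p\alpha-2 .
\ee

\section{Sector diagrams and the main results}

Let $\Hc$ be real and $\Lc$ be as in \S\ref{sec:loc}. In what follows, $C$ runs over the chambers, while $I$ and $D$ run over the arcs and the hemispheres at resonant points. We orient all these cells and denote by $\Lc_C,\Lc_I,\Lc_D$ the $1$-dimensional spaces of sections of $\Lc$ over them.

\begin{Defi}
The {\em sector diagram} of $(\Hc,\Lc)$ is the diagram
\[
\bigoplus_C\Lc_C\ \buildrel\del'\over\longleftarrow\ \bigoplus_I\Lc_I\ \buildrel\del''\over\lra\ \bigoplus_D\Lc_D .
\]
The matrix element $\Lc_I\to\Lc_C$ of $\del'$ is the parallel transport times the incidence sign if $I$ lies in the boundary of $C$, and is zero otherwise. The matrix elements of $\del''$ are defined in the same way.
\end{Defi}

Thus $\del'$ moves from an arc into the real plane, and $\del''$ moves from it in the imaginary direction. We will see that $V=\Ker\del'\cap\Ker\del''$ and deduce our first main result.

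\begin{thm}\label{thm:real}
Let $\Hc$ be real.

(a) For any complex local system $\Lc$ of rank $1$ on $U$ with nontrivial monodromy around each line, $\dim H^1(U,\Lc)\leq 1$.

(b) We have $e_3\leq 1$, $e_4\leq 1$, and $e_k=0$ for all other $k\geq 2$.

(c) If $\Hc$ is simplicial, then $e_4=0$.
\end{thm}

Our second main result needs no reality assumption.

\begin{thm}\label{thm:complex}
For any $\Hc$ we have $e_k=0$ for $k\geq 6$, and
\[
e_2\leq 2,\qquad e_3\leq 4,\qquad e_4\leq 7,\qquad e_5\leq 3 .
\]
In particular, $b_1(F)=n-1+e_2+2e_3+2e_4+4e_5\leq n+35$.
\end{thm}

\section{From a cohomology class to its sectors: the tube cells}\label{sec:tube}

In this section $\Hc$ is real. Restricting $x\in V=H^1_c(X^\circ,\Lc)$ to an arc $I$, we get its {\em period} $x_I\in H^1_c(I,\Lc)=\Lc_I$.

\begin{prop}\label{prop:sector}
(a) The map $x\mapsto(x_I)$ identifies $V$ with $\Ker\del'\cap\Ker\del''$.

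(b) We have $p\in P(x)$ iff $x_I\neq 0$ for some arc $I$ at $p$.

(c) If $x$ is the class of $\eta\in V^{1,0}$, then $x_I=\int_I\eta$.
\end{prop}

\pf (a) Take one of the lines as the line at infinity, so that $U\subset\CC^2=\RR^2+i\RR^2$. The directions of the other lines form an arrangement of at least two lines through $0\in\RR^2$. Its faces $A$ are the point $0$, open rays and open angles. Decompose $U$ into its intersections with the tube cells $\RR^2+iA$.

For $A=0$ we get the union of the chambers. For a ray $A$ we get the product of $iA$ with a union of open strips and half-planes, cut out by the lines parallel to $A$. For an angle $A$ we get the whole tube cell. So $U\setminus U(\RR)$ is stratified by convex cells of dimensions $3$ and $4$, whence
\[
H^q_c(U\setminus U(\RR),\Lc)=0,\qquad q\leq 2.
\]

The space $Z=X^\circ\setminus X^\circ(\RR)$ is the union of the open part $U\setminus U(\RR)$ and the hemispheres. Therefore $H^1_c(Z,\Lc)=0$, and $H^2_c(Z,\Lc)$ embeds into $\bigoplus_D H^2_c(D,\Lc)=\bigoplus_D\Lc_D$. We obtain an exact sequence
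\[
0\lra V\lra H^1_c(X^\circ(\RR),\Lc)\lra\bigoplus_D\Lc_D .
\]
The surface $X^\circ(\RR)$ is the union of the chambers and the arcs, so the middle term is $\Ker\del'$. The last map can be computed after restriction to the $E_p^\circ$. There it is the coboundary from arcs to hemispheres, i.e., $\del''$.

(b) The curve $E_p^\circ$ is the union of $m_p$ arcs and two hemispheres, so $H^1_c(E_p^\circ,\Lc)$ embeds into the sum of the $\Lc_I$.

(c) Near the puncture $z_j=E_p\cap\wt H$, the form $\eta|_p$ has a primitive equal to $(z-z_j)^{1-\alpha_H}$ times a holomorphic function. This primitive tends to $0$ at $z_j$. Multiply these primitives by cutoff functions and subtract their differentials from $\eta|_p$. We get a representative with compact support which has the same integrals over the arcs. \qed

\vskip .2cm

Now let $P$ be a nonempty set of resonant points. Choose an affine chart of $\PP^2(\RR)$ containing all the vertices, and a Euclidean metric on it. Among the pairs $(p,H)$ with $p\in P$, $H\in\Hc$ and $p\notin H$, choose one for which the distance from $p$ to $H$ is minimal. We call it a {\em nearest pair} for $P$.

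Let $m=m_p$. Number the lines $H_1,\dots,H_m$ through $p$ so that the points $q_j=H_j\cap H$ come in this order along $H$. For $1\leq j\leq m-1$, let $I_j$ be the arc at $p$ corresponding to the angle $q_jpq_{j+1}$. Let $I_m$ be the remaining arc. Note that $I_{m-1},I_m,I_1$ are consecutive on $E_p(\RR)$.

\begin{prop}\label{prop:kelly}
Let $(p,H)$ be a nearest pair for $P$, and let $x\in V$ be such that $P(x)\subset P$.

(a) We have $x_{I_j}=0$ for $2\leq j\leq m-2$.

(b) If a line of $\Hc$ other than $H,H_1,\dots,H_m$ meets the open segment $(q_1,q_m)$, then also $x_{I_1}=0$ or $x_{I_{m-1}}=0$.
\end{prop}

\pf We first show that the closed triangle $pq_1q_m$ contains no points of $P$ except possibly its three corners. A point of the triangle which is different from $p$ and does not lie on $H$ is closer to $H$ than $p$ is, so it is not in $P$.

Next, let $q\in(q_1,q_m)$, and let $o\in H$ be the foot of the perpendicular from $p$. Then $q$ lies on one of the segments $[o,q_1)$, $[o,q_m)$, say the second one. Since $H_m$ is not parallel to $H$, we have
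\[
0\,<\,\operatorname{dist}(q,H_m)\,\leq\,\operatorname{dist}(o,H_m)\,<\,\operatorname{dist}(o,p)\,=\,\operatorname{dist}(p,H).
\]
So $q\notin P$, as claimed.

Let $C_j$ be the chamber contained in the triangle $pq_jq_{j+1}$ and having $p$ as a vertex. If $p$ is the only vertex of $C_j$ lying in $P$, then the $C_j$-component of the equation $\del'x=0$ says that $x_{I_j}=0$. For $2\leq j\leq m-2$ this is the case, which proves (a).

A line as in (b) enters the triangle $pq_1q_m$ and must leave it through one of the open sides $(p,q_1)$, $(p,q_m)$, say the first. It then separates $p$ from $q_1$, so $q_1$ is not a vertex of $C_1$. The same equation gives $x_{I_1}=0$. \qed

\section{From a cohomology class to an isotropic vector}\label{sec:iso}

In this section $\Hc$ is arbitrary. Since $\Lc$ is unitary, we can identify $\Lc\otimes\ol\Lc$ with the constant sheaf $\CC$. For $x,y\in V=H^1_c(X^\circ,\Lc)$ let
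\[
\langle x,y\rangle\,\in\,H^2(X,\CC)
\]
be the image of $i\,x\cup\ol y\in H^2_c(X^\circ,\CC)$. This pairing is Hermitian, so the class $N_x=\langle x,x\rangle$ is real. Put $a(x)=N_x\cdot\ell$ and $a_p(x)=N_x\cdot E_p$. Then $N_x=a(x)\ell-\sum_p a_p(x)E_p$.

\begin{prop}\label{prop:N}
(a) For any $x\in V$ we have $a_p(x)=0$ if $p$ is not resonant, and
\be\label{eq:mass}
\sum_{p\in H}a_p(x)=a(x)\quad\text{for each }H\in\Hc,\qquad\qquad \sum_p a_p(x)^2=a(x)^2 .
\ee

(b) Let $0\neq x\in V^{1,0}$. Then $a(x)>0$, all $a_p(x)\geq 0$, and $a_p(x)\neq 0$ iff $p\in P(x)$. The same holds for $0\neq x\in V^{0,1}$, with the signs reversed.
\end{prop}

\pf (a) The class $N_x$ comes from $H^2_c(X^\circ)$. So it is orthogonal to each $\wt H$ and to each non-resonant $E_p$. Further, $x\cup x\in H^2_c(X^\circ,\Lc^{\otimes 2})$ vanishes by skew symmetry, as $\Lc$ has rank $1$. Therefore $N_x^2=0$.

(b) Let $x$ be the class of a holomorphic form $\eta$ on $Y$. Then $\pi^*N_x$ is the class of $i\,\eta\wedge\ol\eta$. It has positive intersection with a K\"ahler class, so $N_x\neq 0$. The numbers $a(x)$ and $a_p(x)$ are, up to the factor $1/k$, the integrals of $i\,\eta\wedge\ol\eta$ over the preimages of a generic line and of $E_p$. So they are nonnegative, and $a_p(x)=0$ for a resonant $p$ iff $\eta|_p=0$. A nonzero isotropic vector has $a(x)\neq 0$. The case of $V^{0,1}$ follows by conjugation. \qed

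\begin{lem}\label{lem:23}
If $V^{1,0}\neq 0$, then $m_p<2n/3$ for each multiple point $p$.
\end{lem}

\pf Take $x\in V^{1,0}$ with $a(x)=1$, and write $a_p=a_p(x)$. Fix a multiple point $o$. Let $n'=n-m_o>0$ be the number of lines not containing $o$. For a multiple point $p\neq o$, let $m'_p$ be the number of these lines which contain $p$. Then $m'_p\geq 2$, so
\[
\sum_{p\neq o}(m'_p)^2\,\leq\,2\sum_{p\neq o}m'_p(m'_p-1)\,\leq\,2n'(n'-1).
\]
Summing the first relation of \eqref{eq:mass} over the lines not containing $o$, we get $n'=\sum_{p\neq o}m'_pa_p$. The Cauchy--Schwarz inequality and the second relation now give
\[
(n')^2\,\leq\,2n'(n'-1)(1-a_o^2).
\]
Hence $a_o^2<1/2$, and in particular $a_o<3/4$.

Summing the first relation over the lines containing $o$, we get $\sum_{p\neq o}a_p\geq m_o(1-a_o)>m_o/4$. Therefore $n'\geq 2\sum_{p\neq o}a_p>m_o/2$. \qed

\vskip .2cm

We now take equal exponents $\alpha$, with denominator $k$, and suppose that $e=\dim W_\alpha>0$. Let $P$ be the union of the supports of all $\eta\in W_\alpha$. For $p\in P$ we have $k|m_p$, and $m_p\alpha\geq 2$ by \eqref{eq:SC}. Put
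\[
Q=\sum_{p\in P}m_p^2,\qquad S=\sum_{p\in P}m_p .
\]

\begin{prop}\label{prop:ineq}
We have
\[
n^2\,\leq\,Q,\qquad\qquad \frac{e}{e+1}\,n^2\,\leq\,Q-\frac{S}{\alpha}.
\]
\end{prop}

\pf Summing the first relation of \eqref{eq:mass} over all lines gives
\be\label{eq:sum}
\sum_{p\in P}m_p\,a_p(x)\,=\,n\,a(x),\qquad x\in W_\alpha .
\ee
For $x\neq 0$, the Cauchy--Schwarz inequality and the second relation of \eqref{eq:mass} imply $n^2\leq Q$.

To prove the other inequality, use the positive definite Hermitian form $a$ as the scalar product on $W_\alpha$. Then $a_p(x)=(A_px,x)$ for a nonnegative Hermitian operator $A_p$. By \eqref{eq:SC}, its rank is at most $m_p\alpha-1$. Putting $\tau_p=\tr A_p$, we therefore have $\tr(A_p^2)\geq\tau_p^2/(m_p\alpha-1)$.

For any Hermitian $A$, the mean value of $(Ax,x)^2$ on the unit sphere of $\CC^e$ equals
\[
\frac{(\tr A)^2+\tr(A^2)}{e(e+1)} .
\]
So, averaging the second relation of \eqref{eq:mass}, we find
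\[
\sum_{p\in P}\tau_p^2\,\frac{m_p\alpha}{m_p\alpha-1}\,\leq\,e(e+1).
\]
Taking traces in \eqref{eq:sum} gives $\sum m_p\tau_p=ne$. Hence, again by Cauchy--Schwarz,
\[
n^2e^2\,\leq\,e(e+1)\sum_{p\in P}m_p^2\,\frac{m_p\alpha-1}{m_p\alpha}\,=\,e(e+1)\Bigl(Q-\frac S\alpha\Bigr). \tag*{\qed}
\]

\vskip .2cm

We now prove Theorem \ref{thm:complex}. By Lemma \ref{lem:23}, Theorem \ref{thm:langer} applies (the condition on double points holds as $n\geq 3$). Together with \eqref{eq:pairs}, it gives
\be\label{eq:QS}
Q-S\,<\,n^2,\qquad\qquad Q-2S\,<\,\tfrac23\,n^2 .
\ee
Since $n^2\leq Q$, the second inequality implies $Q<6S$. So there is $p\in P$ with $m_p\leq 5$. As $k|m_p$ and $m_p\alpha\geq 2$, we conclude that
\[
W_\alpha\neq 0\quad\Longrightarrow\quad k\leq 5\ \text{ and }\ \alpha\geq 2/5 .
\]
By \eqref{eq:ek}, $e_k=0$ for $k\geq 6$. We also get $W_{1/3}=W_{1/4}=0$.

It remains to combine \eqref{eq:QS} with the second inequality of Proposition \ref{prop:ineq}. This is done in the following table. In the last row we use the inequality $Q\geq 5S$, which holds because $5|m_p$.
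\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
\alpha& Q-S/\alpha\text{ is at most}& e/(e+1)\text{ is less than}& e\text{ is at most}\\ \hline
2/5,\ 1/2& Q-2S& 2/3& 1\\
2/3& \tfrac12(Q-2S)+\tfrac12(Q-S)& 5/6& 4\\
3/4& \tfrac13(Q-2S)+\tfrac23(Q-S)& 8/9& 7\\
3/5& \tfrac{10}9(Q-2S)& 20/27& 2
\end{array}
\]
Applying \eqref{eq:ek} with $\alpha=1/2,\,2/3,\,3/4,\,3/5$, we obtain the bounds on $e_2,e_3,e_4,e_5$. Theorem \ref{thm:complex} is proved.

\section{Complex conjugation and the nearest pair}\label{sec:conj}

Let $\Hc$ be real and $\Lc$ be as in \S\ref{sec:loc}, with exponents not necessarily equal.

\begin{prop}\label{prop:support}
The vectors $N_x$, $x\in V$, lie on one line in $H^2(X,\RR)$. All nonzero $x\in V$ have the same support.
\end{prop}

\pf Let $\sigma$ be the complex conjugation on $X$. The curves $\ell$ and $E_p$ can be taken to be $\sigma$-invariant, and $\sigma$ reverses their orientation. So $\sigma^*=-1$ on $H^2(X)$.

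Since the $f_H$ and the $\alpha_H$ are real, the rule $s\mapsto\ol{s\circ\sigma}$ is an antilinear isometric involution of $\Lc$ lying over $\sigma$. It induces an antilinear involution $x\mapsto x^\dagger$ of $V$, and
\[
\langle x^\dagger,y^\dagger\rangle\,=\,\sigma^*(i\,\ol x\cup y)\,=\,-\sigma^*\langle y,x\rangle\,=\,\langle y,x\rangle .
\]
Let $V_\RR$ be the fixed space of $\dagger$, so that $V=V_\RR\oplus iV_\RR$. For $u,v\in V_\RR$ we get $\langle u,v\rangle=\langle v,u\rangle$, and therefore
\[
N_{u+iv}\,=\,N_u+N_v .
\]
All three vectors here are isotropic, so $N_u\cdot N_v=0$. Thus the $N_u$, $u\in V_\RR$, span a subspace of isotropic vectors, and this subspace contains all the $N_x$. It has dimension $\leq 1$, which is the first claim.

By Proposition \ref{prop:N}(b), all nonzero classes of type $(1,0)$ or $(0,1)$ then have the same support. Since restriction to $E_p^\circ$ preserves types, the support of any class is the union of the supports of its two Hodge components. \qed

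\vskip .2cm

We now prove the three parts of Theorem \ref{thm:real}.

\vskip .2cm

(a) Suppose first that $\Lc$ has finite order and $\dim V\geq 2$. Let $P$ be the common support of the nonzero classes. It is nonempty by Proposition \ref{prop:sector}. Let $(p,H)$ be a nearest pair for $P$, and $m=m_p$. There is a nonzero $x\in V$ with $x_{I_{m-1}}=0$. By Proposition \ref{prop:kelly}(a), its periods at $p$ vanish on all arcs except possibly $I_m$ and $I_1$.

These two arcs are separated by the puncture $E_p\cap\wt H_1$. The two components of the equation $\del''x=0$ at $p$ express $x_{I_1}$ as a transport of $x_{I_m}$, through one hemisphere and through the other. The two transports differ by the monodromy around the puncture, which is not $1$. Hence $x_{I_m}=x_{I_1}=0$. So $p\notin P(x)=P$, a contradiction.

For general $\Lc$ we use the theorem of Arapura and Budur--Wang \cite{Ar,BW}: the characters of $\pi_1(U)$ with $\dim H^1\geq 2$ form a finite union of torsion translates of subtori. Characters of finite order are Zariski dense in this set. Nontriviality of the monodromy around each line is a Zariski open condition. So the general case follows from the case of finite order.

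\vskip .2cm

(b) By (a), $e_k\leq 1$ for all $k\geq 2$. By Theorem \ref{thm:complex}, it remains to exclude $k=2$ and $k=5$.

Let $0\neq\eta\in W_\alpha$. Let $(p,H)$ be a nearest pair for $P(\eta)$, and $m=m_p$. Choose a real coordinate $z$ on $E_p$ whose point $\infty$ lies in an arc with nonzero period. Write $\eta|_p$ as in \eqref{eq:SC}, so that $g\neq 0$. By Proposition \ref{prop:sector}(c), an arc with zero period is a bounded interval $I$ such that
\[
\int_I g(z)\prod_j|z-z_j|^{-\alpha}\,dz\,=\,0 .
\]
So both the real and the imaginary part of $g$ have a zero in $I$, and at least one of these two polynomials is nonzero. Therefore
\be\label{eq:zeros}
\#\{\text{arcs at }p\text{ with zero period}\}\,\leq\,\deg g\,\leq\,m\alpha-2 .
\ee
By Proposition \ref{prop:kelly}(a), the left hand side is at least $m-3$. We conclude that
\be\label{eq:key}
m(1-\alpha)\,\leq\,1 .
\ee
Since $m\geq 3$, this forces $\alpha\geq 2/3$. Thus $W_{1/2}=W_{2/5}=W_{3/5}=0$, and $e_2=e_5=0$ by \eqref{eq:ek}.

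\vskip .2cm

(c) Suppose that $e_4\neq 0$. Then $4|n$, and the argument just given applies with $\alpha=3/4$. As $4|m$, the inequality \eqref{eq:key} gives $m=4$. By \eqref{eq:zeros}, $I_2$ is the only arc at $p$ with zero period. By Proposition \ref{prop:kelly}(b), no further line meets the segment $(q_1,q_4)$. So $q_2$ and $q_3$ are double points, with no vertex between them.

If $\Hc$ is simplicial, then the two chambers adjacent to $[q_2,q_3]$ are triangles with sides on $H,H_2,H_3$. Their sides on $H_2$ cover the whole real line $H_2(\RR)$, so the only vertices on $H_2$ are $p$ and $q_2$. Therefore $n=m+1=5$, contradicting $4|n$.

Theorem \ref{thm:real} is proved.

\section{Examples and complements}

\paragraph{Arrangements of higher rank.}
Consider a central hyperplane arrangement of rank $\geq 3$ in $\CC^r$. By the Lefschetz theorem, the first cohomology of its Milnor fiber, with the monodromy action, does not change under restriction to a generic $3$-dimensional subspace. The same is true for $H^1$ of a local system on the projectivized complement. For a real arrangement the subspace can be chosen real. Hence Theorem \ref{thm:complex} and parts (a), (b) of Theorem \ref{thm:real} hold in any rank $\geq 3$.

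\paragraph{The graph of double points.}
Let $\Gamma$ be the graph on the set $\Hc$ in which two lines are joined if they meet in a double point. The following statement contains the conjecture of \cite{SS}, in both its projective and its affine form.

\begin{cor}\label{cor:graph}
Suppose that $\Gamma$ is connected, or becomes connected after removing one line. Then the monodromy acts trivially on $H^1(F,\CC)$.
\end{cor}

\pf By Theorem \ref{thm:complex}, only $k=2,3,4,5$ need to be considered, and these are prime powers. For them we use the modular inequality, as in \cite{Ba}. It says the following \cite{PS1,PS2}. Let $r$ be a prime. Consider the functions $c:\Hc\to\FF_r$ such that, at each vertex $p$, the values of $c$ on the lines through $p$ are all equal if $r\nmid m_p$, and sum to zero if $r|m_p$. If these functions form a space of dimension $\beta_r+1$, then $e_{r^s}\leq\beta_r$ for all $s\geq 1$.

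For any $r$, including $r=2$, such a function takes equal values on two lines meeting in a double point. So, after subtracting a constant, we can assume that $c$ vanishes on all lines except possibly one. The condition at any vertex on that line then shows that $c=0$. Thus $\beta_r=0$. \qed

\paragraph{Cases of equality.}
The second inequality of Proposition \ref{prop:ineq} is an equality in the following classical examples.
\begin{itemize}
\item The complete quadrangle, with $n=6$ and four triple points. Here $\dim W_{2/3}=1$. This arrangement is real, so the bound $e_3\leq 1$ is attained.

\item The arrangement $(x^3-y^3)(y^3-z^3)(z^3-x^3)=0$, with $n=9$ and twelve triple points. Here $\dim W_{2/3}=2$.

\item The Hesse arrangement, with $n=12$ and nine quadruple points. Here $\dim W_{1/2}=1$ and $\dim W_{3/4}=2$, so the bound $e_2\leq 2$ is attained.
\end{itemize}
The last two examples show that the reality assumption cannot be dropped from parts (a) and (b) of Theorem \ref{thm:real}. We have no reason to believe that the bounds on $e_3,e_4,e_5$ in Theorem \ref{thm:complex} are sharp.

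\paragraph{The eigenvalues of order 4.}
Our proofs give two necessary conditions for a real arrangement to have $e_4\neq 0$. Some chamber must have a side joining two double points, and
\[
\sum_{4|m_p}m_p^2\,\geq\,n^2 .
\]
The icosidodecahedral arrangement of \cite{Y2} has $16$ lines, $15$ quadruple points and $30$ double points. It just fails the second condition, as $240<256$, although it has $\beta_2\neq 0$.

The conjecture of \cite{PS2} also predicts that $e_4=e_2$. By Theorem \ref{thm:real}(b), for real arrangements this prediction is equivalent to $e_4=0$. We have proved it only under the additional assumptions just discussed.

\end{document}
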